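\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
\newcommand{\G}{\Gamma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\rk}{rk}
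\DeclareMathOperator{\Av}{Av}
\title{The plectic Galois action on the cohomology of\\ Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $S$ be a Shimura variety with reflex field $E$, whose group is the restriction of scalars of a group $H$ over a totally real field $F$. The plectic conjecture of Nekov\'a\v{r} and Scholl \cite[Conjecture 6.1]{NS} predicts that the action of $\Gal(\Qbar/E)$ on the $\ell$-adic intersection cohomology of $S$ extends canonically to a much larger group $\G^\pl_\mu$, which contains a separate Galois group for each real place of $F$.

For $H=GL_2$, Davidescu and Scholl \cite{DS} obtained a noncanonical action on $H^*(S)$ by computing the extension classes in the cohomology and appealing to Nekov\'a\v{r}'s semisimplicity theorem \cite{Ne}. Jiang and Pan \cite{JP} constructed an action on certain localisations of the locally analytic completed cohomology, again for $GL_2$. For general groups there is a local theory, giving partial Frobenius operators at one prime at a time \cite{Lee,LH2,DHKZ}, and Li-Huerta \cite{LH1} has proved the analogous conjecture over function fields. Over number fields, the local theory does not relate the operators at different primes.

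Here we take $H$ to be any absolutely simple adjoint group and $S$ to be of abelian type, compact or not. We show (Theorem \ref{thm:main}) that the partial Frobenius operators fit together into a continuous action of an explicit open subgroup $\G^\flat\subset\G^\pl_\mu$ on $H^*(S)$ and $H^*_c(S)$, extending the Galois action. This holds for every $\ell$, in every degree and for every automorphic local system. It holds with torsion coefficients if $\ell$ does not divide the order of the Weyl group.

The group $\G^\flat$ is all of $\G^\pl_\mu$ when the Galois action on the Dynkin diagram is as large as possible. For symplectic and odd orthogonal groups this just means that the Galois closure of $F$ has the full symmetric group. In these cases we deduce the plectic conjecture for compact $S$, and for noncompact $S$ with coefficients of regular weight (Corollary \ref{cor:plectic}). For other fields we obtain it only up to finite index. The last section lists what remains open.

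The proof does not determine the Galois representation on $H^*(S)$, and uses neither semisimplicity nor any knowledge of extension classes. We show instead that a relation between partial Frobenius operators holds on all of the cohomology once it holds on sufficiently general cusp forms. We first add tame level at many auxiliary primes. A vanishing theorem which is uniform in those primes, together with a depth argument, moves the problem to the middle degree. We then vary the weight $\ell$-adically, which moves it to forms that are Steinberg at a place above $\ell$. These have large monodromy, and the relation can be checked on them directly.

Several ideas are borrowed. The auxiliary primes are in the spirit of Taylor and Wiles. The vanishing theorem is a tamely ramified relative of those in \cite{CS,AHTW}. Testing identities on forms of general weight is an idea of Emerton, applied to plectic questions in \cite{JP}, and our count of such forms adapts an argument of Fu \cite{Fu}. The use of Steinberg forms and of inner forms with one noncompact place follows Kret and Shin \cite{KS}.

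We rely on the preprints \cite{BP,DHKZ,FS}, and on the endoscopic classification for quasi-split classical groups \cite{Ar,Mok}, whose outstanding hypotheses are the subject of \cite{AGIKMS,HD}.

\section{Shimura varieties of abelian type}

Let $F$ be totally real of degree $r>1$, and put $\Sigma=\Hom(F,\Qbar)$. Let $H/F$ be adjoint and absolutely simple, and $G=R_{F/\Q}H$. We fix a Shimura datum $(G,X)$ of abelian type, with reflex field $E$, Hodge cocharacter $\mu=\sum_\tau\mu_\tau$ and dimension $d=\sum_\tau d_\tau$. Let $\Sigma'=\{\tau\mid\mu_\tau\ne0\}$ be the set of noncompact places.

Fix a prime $\ell$ and an isomorphism $\mathbb{C}\simeq\Qlbar$. Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$ which splits $G$ and contains the square roots of all elements of $\Z_\ell^*$. We enlarge it when convenient. The representation of $G$ of highest weight $\lambda$ is written $V_\lambda$.

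A \emph{level} is a compact open subgroup $K=\prod K_p\subset G(\mathbb{A}_f)$ such that $K_p$ is neat for at least two primes $p\neq\ell$. A prime $q\ne\ell$ is \emph{good} for $K$ if $K_q$ is hyperspecial. Cohomology of the Shimura variety $S_K$ always means \'etale cohomology over $\Qbar$. We use the same letter for a representation of $K$ and its local system. A \emph{Frobenius element at $q$} is any element of a decomposition group at $q$ in $\G_\Q=\Gal(\Qbar/\Q)$ which lifts the geometric Frobenius.

\subsection*{The plectic Galois group}

The group $\G^\pl=\Aut(F\otimes\Qbar/F)$ consists of the tuples $\gamma=(\gamma_\tau)\in\G_\Q^\Sigma$ for which $\tau\mapsto\gamma_\tau\tau$ is a permutation of $\Sigma$. It contains $\G_\Q$ diagonally. It acts on any $\G_\Q$-equivariant object lying over $\Sigma$, by applying $\gamma_\tau$ to the fibre at $\tau$.

In particular it acts on the Dynkin diagram $\cD=\coprod\cD_\tau$ of $G$. For $\tau\in\Sigma'$ the cocharacter $\mu_\tau$ determines a vertex of $\cD_\tau$, whose field of definition we call $E_\tau$. The plectic reflex group $\G^\pl_\mu$ is the stabiliser of the set of these vertices. Define
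\[
\G^\flat=\Bigl\{\gamma\in\G^\pl_\mu\Bigm|\gamma\text{ acts on }\coprod_{\tau\in\Sigma'}\cD_\tau\text{ in the same way as some element of }\G_E\Bigr\}.
\]
This is an open subgroup of $\G^\pl_\mu$.

Let $\G_\tau\subset\G_\Q$ be the subgroup fixing $\cD_\tau$ pointwise. For $\sigma\in\G_\tau$, let $\sigma_{[\tau]}\in\G^\pl$ have component $\sigma$ at $\tau$ and $1$ elsewhere. Let $\G^c$ be the normal subgroup of $\G^\pl_\mu$ on which $\gamma_\tau=1$ for all $\tau\in\Sigma'$. Then $\G^\flat$ is generated by $\G^c$, $\G_E$ and the $\sigma_{[\tau]}$ with $\tau\in\Sigma'$.

Let $L/\Q$ be the Galois extension cut out by $\cD$. If $\G_\Q$ and $\G^\pl$ have the same image in $\Aut\cD$, then $\G^\flat=\G^\pl_\mu$. Triality forms are not of abelian type \cite[2.3]{De1}, so this condition reads
\begin{equation}\label{eq:generic}
\Gal(L/\Q)=\begin{cases}\mathfrak{S}_r&\text{if $H$ is an inner form of a split group,}\\ (\Z/2)\wr\mathfrak{S}_r&\text{otherwise.}\end{cases}
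\end{equation}

\subsection*{Partial Frobenius operators}

For levels $K'\lhd K$ and $a\ge1$, regard $R\G_c(S_{K'},\cO/\ell^a)$ as an object of the derived category of $\cO/\ell^a[K/K']$-modules. A \emph{natural automorphism} is a family of automorphisms of these objects, compatible with change of $a$ and $K$, with pullback and trace maps, and with translation by $G(\mathbb{A}_f)$. Natural automorphisms form a profinite group $\mathcal N$, which receives a map from $\G_E$. It acts on $H^*_c(S_K,V)$ for all continuous $V$, commuting with Hecke operators.

Let $\gamma\in\G^\pl_\mu$ act on $\cO(-d)$ by $\prod_\tau\mathrm{cyc}(\gamma_\tau)^{-d_\tau}$. We make $\mathcal N\times\G^\pl_\mu$ act on cohomology without supports by requiring the Poincar\'e pairing into $\cO(-d)$ to be equivariant.

Let $G$ be unramified at $q\ne\ell$, and let $\sigma$ be a Frobenius element at $q$. Let $\mu'$ be a sum of some of the $\mu_\tau$, fixed by $\sigma^k$. Its Hecke polynomial is
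\[
P_{\mu',\sigma^k}(X)=\det\bigl(X-q^{kd'/2}\,r_{\mu'}(s^k)\bigr).
\]
Here $d'$ is the corresponding sum of the $d_\tau$, and $s\in\hat G\rtimes\sigma$ is the Satake parameter, so that the coefficients lie in the spherical Hecke algebra. As usual $r_{\mu'}$ is the minuscule representation attached to $\mu'$, with trivial Galois action on its highest weight line. We follow \cite{DHKZ} in choosing between this representation and its dual; the choice plays no role below.

\begin{prop}\label{prop:ES}
For $\tau\in\Sigma'$ and $\sigma\in\G_\tau$ as above, there is a natural automorphism $\varphi_{\sigma,\tau}$, the partial Frobenius. If $q$ is good for $K$ and $V$ is a representation of $K^q$, the following hold on $H^*_c(S_K,V)$ and on $H^*(S_K,V)$.

(i) For any Frobenius element $\sigma$ at $q$ with $\sigma^k\in\G_E$, we have $P_{\mu,\sigma^k}(\sigma^k)=0$.

(ii) Let $\sigma\in\G_\tau$, $\varphi=\varphi_{\sigma,\tau}$ and $k=[L:\Q]$. Then $\varphi$ commutes with $\sigma^k$, and
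\[
P_{\mu_\tau,\sigma}(\varphi)=0,\qquad P_{\mu-\mu_\tau,\sigma^k}(\sigma^k\varphi^{-k})=0.
\]
On $H^*$, the operator $\varphi$ means the action of the pair $(\varphi,\sigma_{[\tau]})$.
\end{prop}

\begin{proof}
This is the content of \cite[Theorem IV, Corollary V]{DHKZ}, where for (ii) it is assumed that $q$ splits completely in $F$. That assumption only serves to write $G_{\Q_q}$ as a product, as we now recall.

By \cite[Theorem I]{DHKZ}, the Hodge--Tate period map at infinite level at $q$ is the base change of a map $\bar\pi$ from the Igusa stack to $\mathrm{Bun}_G$. By \cite[\S5]{DHKZ}, the compactly supported cohomology is the stalk at the trivial bundle of $T_{r_\mu}(R\bar\pi_!V)[-d](-d/2)$, where $T$ is the Hecke functor of \cite{FS}.

Since $\sigma\in\G_\tau$, the embedding $\tau$ picks out a place $w\mid q$ of degree one. The split group $H_{F_w}$ is a direct factor of $G_{\Q_q}$, and correspondingly $r_\mu=r_{\mu_\tau}\otimes r_{\mu-\mu_\tau}$. By \cite[IX.2]{FS}, the Weil groups of the two factors act separately, and the diagonal action is the Galois action. Define $\varphi$ to be $q^{d_\tau/2}$ times the action of $\sigma$ on the first factor. The Hecke functors are linear functors of stable $\infty$-categories, so they respect module structures and $\varphi$ is natural.

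As $G$ has trivial centre, the spectral action \cite[X]{FS} is available for all $\ell$. The Cayley--Hamilton theorem, applied to the vector bundles attached to $r_\mu$ and to its two factors, gives the relations. Their coefficients act through the Satake isomorphism by \cite[IX.7]{FS}.

The relations on $H^*$ follow by duality, since transposition of Hecke operators replaces each root $y$ of $P_{\mu',\sigma^k}$ by $q^{kd'}/y$.
\end{proof}

In the situation of (ii), let $a_i$ and $b_j$ be the roots of the two polynomials, and put
\[
D_{\sigma,\tau}=\prod_{i\ne i'}\prod_{j,j'}\bigl(a_i^kb_j-a_{i'}^kb_{j'}\bigr).
\]
This is an element of the spherical Hecke algebra at $q$. It is nonzero, because $a_i/a_{i'}$ is a nonconstant function of the Satake parameter at $w$, on which the $b_j$ do not depend.

\begin{lem}\label{lem:pin}
Specialise the Hecke algebra at a character where $D_{\sigma,\tau}\neq0$, and let $\sigma^k$ act on a finite-dimensional vector space. There is at most one operator $\varphi$ commuting with $\sigma^k$ such that $P_{\mu_\tau,\sigma}(\varphi)=0$ and all eigenvalues of $\sigma^k\varphi^{-k}$ are among the $b_j$.
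\end{lem}

\begin{proof}
The $a_i$ are distinct, so $\varphi$ is semisimple. Its $a_i$-eigenspace is the sum over $j$ of the generalised $a_i^kb_j$-eigenspaces of $\sigma^k$.
\end{proof}

\subsection*{Tame level}

Let $q\ne\ell$ be a prime at which $G$ splits. Let $B=TN$ be a Borel subgroup over $\Q_q$, and $I_1$ the corresponding pro-$q$ Iwahori subgroup. Let $\Omega\subset X_*(T)$ be the Weyl orbit of $\mu$. Choose a generator $\zeta$ of $\F_q^*$ and put
\[
t_\nu=\nu(\zeta)\in T(\F_q),\qquad \delta=\prod_{\nu\neq\nu'\in\Omega}(t_\nu-t_{\nu'})\in\Z[T(\F_q)].
\]

\begin{prop}\label{prop:van}
For $i>d$, all $a$ and all neat $K^q$, the element $\delta$ annihilates $H^i_c(S_{K^qI_1},\cO/\ell^a)$.
\end{prop}

\begin{proof}
Let $\pi$ be the Hodge--Tate period map from the tower at $q$ to the flag variety $\Fl$, and let $\Pi^i$ be the compactly supported cohomology of the tower. The $B$-orbits $\Fl_\nu$ are indexed by $\nu\in\Omega$. Let $\Pi^i_\nu$ be the compactly supported cohomology of $\pi^{-1}\Fl_\nu$. Taking $N(\Q_q)$-coinvariants is exact. So $(\Pi^i)_N$ has a filtration, stable under $T(\Q_q)$ and inertia, with one graded piece for each $\nu$, and this piece is a subquotient of $(\Pi^i_\nu)_N$. We make two claims.

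\smallskip
(a) \emph{Let $\gamma$ be an element of inertia with $q$-adic cyclotomic character $u\in\Z_q^*$. Then $\gamma$ acts on $(\Pi^i_\nu)_N$ as $\nu(u)^{\pm1}$, with a sign independent of $\nu$.}

This is the usual computation of Hecke functors on geometric Eisenstein series; compare \cite{Ham}. Let $\mathcal Y_\nu$ be the stack over $\overline\F_q$ of $B$-bundles on the Fargues--Fontaine curve, with an isomorphism between the induced $T$-bundle and $\nu(\mathcal O(\pm1))$. A point of $\Fl_\nu$ gives a modification of the trivial $B$-bundle, which is of type $\pm\nu$ on the $T$-bundle. Over $Z=\Spd\breve\Q_q(\mu_{q^\infty})$, the divisor of the modification is cut out by the section $t=\log[\epsilon]$ of $\mathcal O(1)$. So we obtain a map
\[
h\colon[\Fl_{\nu,Z}/N(\Q_q)]\to\mathcal Y_\nu\times Z .
\]
The stack of $N$-bundles is the classifying stack of $N(\Q_q)$. Hence a fibre of $h$ is the space of all modifications of a given $B$-bundle which have the inverse type, both for $G$ and for $T$. This is a $B$-orbit in the opposite flag variety, hence an affine space. So $Rh_!$ takes the constant sheaf to a shift and Tate twist of the constant sheaf.

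By the cartesian diagram of \cite[Theorem I]{DHKZ}, the restriction to $\Fl_\nu$ of $R\pi_!(\cO/\ell^a)$ is the pullback of a complex $\mathcal F$ on $\mathcal Y_\nu$. By the projection formula, $(\Pi^*_\nu)_N$ is a shift and Tate twist of $H^*_c(\mathcal Y_\nu,\mathcal F)$. Now $\gamma$ multiplies $t$ by $u$, so it acts on $\mathcal Y_\nu$ in the same way as $\nu(u)^{\pm1}$. It acts trivially on Tate twists. This proves (a).

\smallskip
(b) \emph{If $\Fl_{\nu_0}$ is the closed orbit, then $\Pi^i_{\nu_0}=0$ for $i>d$.}

The closed orbit is a point. The map $\pi$ extends to the minimal compactification, and the point has a basis of neighbourhoods whose preimages come from affinoids $U$ at finite level \cite[\S4.4]{BP}. So $\Pi^i_{\nu_0}$ is a direct limit of groups $H^i(U,j_!\cO/\ell^a)$, where $j$ is the inclusion of the complement of the boundary. These vanish for $i>d$ by Artin vanishing for affinoids \cite[\S7]{BM}.

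\smallskip
Let $i>d$. By (a) we can choose $\gamma$ which acts on each $(\Pi^i_\nu)_N$ as the Teichm\"uller lift of $t_\nu$. Put $p_{\nu'}(X)=\prod_{\nu\ne\nu'}(X-t_\nu)$. By (b), $p_{\nu_0}(\gamma)$ annihilates $(\Pi^i)_N$.

The standard basis elements of the pro-$q$ Iwahori--Hecke algebra are invertible once $q$ is inverted \cite{Vi}. A vector of $(\Pi^i)^{I_1}$ which dies in $(\Pi^i)_N$ is killed by the basis element of a sufficiently contracting element of $T(\Q_q)$, and is therefore zero. So $p_{\nu_0}(\gamma)$ annihilates $(\Pi^i)^{I_1}=H^i_c(S_{K^qI_1},\cO/\ell^a)$.

The basis elements attached to the finite Weyl group commute with $\gamma$, and permute the $t_\nu$ transitively by conjugation. Hence every $p_\nu(\gamma)$ annihilates this group. Finally, Lagrange interpolation gives the polynomial identity
\[
\delta=\sum_\nu p_\nu(X)\prod_{\nu'\ne\nu}p_{\nu'}(t_{\nu'}).\qedhere
\]
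\end{proof}

\subsection*{Completed cohomology}

Let $K$ be a level, and $Q=\{q_1,\dots,q_m\}$ a set of good primes which split completely in $L$. Let $K_0(Q)\subset K$ have Iwahori level at the $q_j$, and let $\Delta$ be its quotient $\prod_jT(\F_{q_j})\otimes\Z_\ell$. Write $\delta_j\in\cO[\Delta]$ for the image of the element $\delta$ at $q_j$. Put $\Lambda=\cO[[K_\ell]]$ and
\[
C_c=R\G_c(S_{K_0(Q)},\Lambda[\Delta]),\qquad C=R\G(S_{K_0(Q)},\Lambda[\Delta]).
\]
Let $\psi\colon C_c\to C$ be the natural map.

A triangulation of the Borel--Serre compactification represents $C_c$ and $C$ by complexes of finite free $\Lambda[\Delta]$-modules in degrees $[0,2d]$. Homotopy classes of maps between such complexes are the inverse limit of those over the finite quotients of $\Lambda[\Delta]$. So $\mathcal N\times\G^\pl_\mu$ acts on both, in the derived category.

The groups $H^i(C_c)$ and $H^i(C)$ are the completed homology and the completed Borel--Moore homology in degree $2d-i$. They are independent of $K_\ell$ and carry an action of $G(\Q_\ell)$. We need two facts about them.
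\begin{itemize}
\item[(C1)] Both complexes are exact in degrees $<d$. The modules $M_c=H^d(C_c)$ and $M=H^d(C)$ are $\cO$-torsion-free, and $\psi\colon M_c\to M$ is injective.
\item[(C2)] Each $\delta_j$ annihilates $H^i(C_c)$ for $i>d$.
\end{itemize}
The first is a theorem of Hansen and Johansson \cite[Theorem 1.4]{HJ}; the injectivity is dual to their surjectivity of $\tilde H^d_c\to\tilde H^d$. The second follows from Proposition \ref{prop:van} by passing to the limit, since the kernel of $\prod T(\F_{q_j})\to\Delta$ has order prime to $\ell$.

Let $\chi$ be a character of $\Delta$. A subscript $\chi$ will denote inverting $\ell$ and taking the $\chi$-part. Suppose that $\chi(\delta_j)\ne0$ for some $j$; then the same is true of $\chi^{-1}$. By (C1) and (C2), $C_{c,\chi^{-1}}$ is concentrated in degree $d$. Poincar\'e duality then identifies $M_\chi$ with the dual of $M_{c,\chi^{-1}}$. In particular:
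\begin{itemize}
\item[(C3)] If $\chi(\delta_j)\neq0$ for some $j$, then $M_\chi$ embeds in a finite free $\Lambda[1/\ell]$-module.
\end{itemize}

\subsection*{Averaging over the weight}

For a function $u$ of dominant weights, put
\[
\Av(u)=\lim_{n\to\infty}\ \sum_{|\lambda|\le n}u(\lambda)\dim V_\lambda\Big/\sum_{|\lambda|\le n}(\dim V_\lambda)^2
\]
when the limit exists. By Weyl's dimension formula the denominator has order $n^{\dim G}$. If $u(\lambda)=O(\dim V_\lambda)$, then the weights on finitely many affine hyperplanes do not contribute.

Let $U\subset G(\Q_\ell)$ be compact open, and $\Lambda_U=\cO[[U]][1/\ell]$. For a finitely generated $\Lambda_U$-module $P$, let $\rk P$ be its rank over the Ore domain $\Lambda_{U_0}$, divided by $[U:U_0]$. Here $U_0$ is any uniform open normal subgroup. The next lemma is an averaged version, for all $G$, of a result of Fu \cite{Fu} for products of $SL_2$. Like his, it uses the completed enveloping algebras of \cite{AW}.

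\begin{lem}\label{lem:av}
We have $\Av(\dim V_\lambda\otimes_{\Lambda_U}P)=\rk P$. If $g$ is a map of bounded complexes of finite free $\Lambda_U$-modules, then
\[
\Av\bigl(\operatorname{rank}H^i(V_\lambda\otimes g)\bigr)=\rk\bigl(\operatorname{im}H^i(g)\bigr).
\]
\end{lem}

\begin{proof}
The rank of a map on cohomology is an alternating sum of the ranks of differentials in the source, the target and the cone. So the second assertion follows from the first, applied to cokernels of matrices.

Put $h=\dim G$ and $B_n=\prod_{|\lambda|\le n}\End V_\lambda$. We must compute the limit of $\dim(B_n\otimes P)/\dim B_n$.

Let $\mathfrak g$ be a Chevalley $\cO$-lattice in the Lie algebra of $G$, and let $\hat U$ be the $\ell$-adic completion of the enveloping algebra of $\ell\mathfrak g$. Modulo a uniformiser $\varpi$ it is a polynomial ring in $h$ variables. If $U_0$ is small, the exponential gives a map $\Lambda_{U_0}\to\hat U[1/\ell]$, compatible with the actions on all $V_\lambda$. This map is injective, because polynomial functions are dense in the continuous functions on $U_0$.

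Let $0\ne y\in\Lambda_{U_0}$, scaled so as to lie in $\hat U$ and to be nonzero modulo $\varpi$. The image $B_n^\circ$ of $\hat U$ in $B_n$ is a lattice. In $B_n^\circ$, each element of the basis of $\ell\mathfrak g$ satisfies a monic integral polynomial of degree $O(n)$. Indeed, root vectors are nilpotent of order $O(n)$, and coroots are semisimple with integer eigenvalues of size $O(n)$. Hence $B_n^\circ/(\varpi,y)$ is spanned by the polynomials of degree $O(n)$ on a fixed hypersurface in $h$-space. It follows that $\dim B_n/B_ny=O(n^{h-1})$. This proves the lemma when $P$ is torsion over $\Lambda_{U_0}$.

Since $G$ is adjoint, $U$ has no nontrivial finite normal subgroup. So $\cO[[U]]/\varpi$ is prime \cite[Theorem A]{AB}, and hence so is $\Lambda_U$. Its localisation at $\Lambda_{U_0}\setminus\{0\}$ is therefore simple Artinian. Thus for any $P$ there are $a>0$ and $b$, with $\rk P=b/a$, and maps in both directions between $P^a$ and $\Lambda_U^b$ with torsion cokernels. The lemma follows from right exactness of the tensor product.
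\end{proof}

\section{Steinberg eigensystems}

Fix a place $v\mid\ell$ of $F$. Kottwitz's Euler--Poincar\'e function on $H(F_v)$ is
\[
f_{EP}=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\operatorname{vol}(U_{\mathfrak f})^{-1}\varepsilon_{\mathfrak f}.
\]
Here $\mathfrak f$ runs over the orbits of facets in the building, $U_{\mathfrak f}$ is the stabiliser, and $\varepsilon_{\mathfrak f}$ is its orientation character, extended by zero. We have $f_{EP}(1)\neq0$. The only irreducible unitary representations on which $f_{EP}$ has nonzero trace are the trivial and Steinberg representations \cite[\S2]{Ko}.

If $\lambda$ is regular, a discrete automorphic representation which is cohomological for $V_\lambda$ is cuspidal and belongs to the discrete series at infinity. If $f_{EP}$ has nonzero trace on it, then by strong approximation it is Steinberg at $v$. For such $\lambda$ the interior cohomology $H^*_!(S_K,V_\lambda)$ is the cuspidal cohomology, and the Hecke algebra acts semisimply on it.

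Let $x$ be a character of the spherical Hecke algebra at the good primes of a level $K$. A continuous finite-dimensional $\Qlbar$-representation of $\G_E$ is \emph{of type $(x,\mu)$} if it is almost everywhere unramified and satisfies the relations of Proposition \ref{prop:ES}(i), specialised at $x$. Representations of $\G_{E_\tau}$ of type $(x,\mu_\tau)$ are defined in the same way.

If $H$ is of type $D_n$, let $\Theta$ be the group of pinned automorphisms of $\hat G$ generated by the outer automorphisms of its simple factors which come from $O_{2n}$. For the other types put $\Theta=1$.

\begin{prop}\label{prop:St}
There is a finite set of affine hyperplanes, including the walls, with the following property. Let $\lambda$ be a dominant weight which avoids them. Let $x$ be the eigensystem of a cuspidal representation of level $K$ which is cohomological for $V_\lambda$ and Steinberg at $v$. Then:

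(i) There is a continuous, almost everywhere unramified homomorphism
\[
\rho\colon\G_\Q\to\hat G^{\ad}(\Qlbar)\rtimes\Gal(L/\Q)
\]
with Zariski dense image. For almost all $q$, the semisimple part of the image of Frobenius is conjugate to the image of $\theta_q(s_q)$, where $s_q$ is the Satake parameter of $x$, and $\theta_q\in\Theta$ commutes with Frobenius.

(ii) For each $\tau\in\Sigma'$ there is a nonzero representation of type $(x,\mu_\tau)$.
\end{prop}

We call such weights $\lambda$ \emph{generic}, and such characters $x$ \emph{Steinberg eigensystems}.

\begin{proof}
We first move $x$ between inner forms, as in \cite[\S6]{KS}. On any inner form of $H$, take a test function which is $f_{EP}$ at $v$ and the Euler--Poincar\'e function of $V_\lambda$ at infinity. The simple trace formula applies, and $f_{EP}$ is stabilising \cite{Ko,La}. So the trace on the discrete spectrum is a nonzero multiple of the stable elliptic terms for the quasi-split form $H^*$. Euler--Poincar\'e functions transfer to nonzero multiples of Euler--Poincar\'e functions. By the remarks above, all representations which contribute to the trace do so with the same sign.

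Linear independence of characters now shows that $x$ comes, almost everywhere, from a cuspidal representation of $H^*$ of weight $\lambda$ which is Steinberg at $v$. It also shows that $x$ occurs, with the same level away from $v$, on any inner form $H'$ which agrees with $H$ at all finite places other than $v$.

(ii) There is such an $H'$ which agrees with $H$ at $\tau$ and is compact at the other real places. Indeed, the only obstruction to prescribing local inner forms lies in the coinvariants $\pi_1(H)_{\G_F}$, and $H^1(F_v,H)$ maps onto this group. The group $R_{F/\Q}H'$ carries a Shimura datum of abelian type with cocharacter $\mu_\tau$ and reflex field $E_\tau$. The $x$-eigenspace in its cohomology is nonzero, and it is of type $(x,\mu_\tau)$ by Proposition \ref{prop:ES}(i).

(i) The group $H^*$ is the adjoint group of a quasi-split unitary, symplectic or special orthogonal group. Pull the cusp forms back to that group, and transfer them to a general linear group by \cite{Ar,Mok}. Since $\lambda$ is generic and the component at $v$ is Steinberg, the transfer is cuspidal. It is self-dual or conjugate self-dual, and regular algebraic up to twist.

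It therefore has a semisimple Galois representation, with the expected Hodge--Tate weights. This satisfies local--global compatibility at $v$, including the monodromy operator \cite{Ca}, and has the expected sign \cite{BC}. So it defines a homomorphism from $\G_F$ to the $L$-group of $H$ modulo the centre of $\hat H$. This matches the Satake parameters, up to $O_{2n}$-conjugacy in type $D_n$. Shapiro's lemma gives $\rho$.

It remains to prove density. Let $\mathfrak l\subset\hat{\mathfrak g}=\bigoplus_\tau\hat{\mathfrak h}_\tau$ be the Lie algebra of the Zariski closure. Its projection to $\hat{\mathfrak h}_\tau$ is reductive. It contains a regular nilpotent element, namely a conjugate of the monodromy operator at $v$. There are finitely many conjugacy classes of such subalgebras, and the proper ones have smaller rank. The projection also contains the Hodge--Tate cocharacter. Up to an automorphism of the root system, this is $\lambda_\tau$ plus the half-sum of positive roots. So the projection is onto if $\lambda$ avoids finitely many hyperplanes.

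If $\mathfrak l\ne\hat{\mathfrak g}$, then by Goursat's lemma its image in the sum of two factors is the graph of an isomorphism. This makes two components $\lambda_\tau$ and $\lambda_{\tau'}$ equal up to a diagram isomorphism, which is excluded by finitely many further hyperplanes.
\end{proof}

Let $\hat G_\mu$ be the product of the factors of $\hat G^{\ad}$ on which $\mu$ is nonzero. The next lemma is a variant of Nekov\'a\v{r}'s semisimplicity criterion \cite{Ne}. It applies equally with $\mu_\tau$ and $E_\tau$ in place of $\mu$ and $E$.

\begin{lem}\label{lem:R}
Let $x$ be a Steinberg eigensystem. All nonzero representations of type $(x,\mu)$ are multiples of a single irreducible representation $R$. For a Frobenius element $\sigma$ at almost any prime, with $\sigma^k\in\G_E$, the characteristic polynomial of $\sigma^k$ on $R$ is $P_{\mu,\sigma^k}$, provided that the image of $\rho(\sigma^k)$ in $\hat G_\mu\rtimes\Gal(L/E)$ avoids a fixed nowhere dense closed subset.
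\end{lem}

\begin{proof}
Let $W\neq0$ be of type $(x,\mu)$, and write $\Omega$ here for the set of weights of $r_\mu$. Let $\cG$ be the Zariski closure of the image of $\G_E$ under the product of $\rho$, the character $c=\mathrm{cyc}^{-1}$, and $W$. Its identity component $\cG^\circ$ maps onto $\hat G^{\ad}\times\mathbb{G}_m$.

Let $e$ be a sufficiently divisible integer. If $\sigma\in\G_E$ is a Frobenius element, its minimal polynomial on $W$ has degree at most $\#\Omega$. Each of its eigenvalues $y$ satisfies $y^e=q^{ed/2}\nu(s_q^e)$ for some $\nu\in\Omega$, and $\nu(s_q^e)$ depends only on the image of $s_q$ in the adjoint group. If we allow $\nu$ to range over $\Theta\Omega$, these are closed conditions on $\cG$. By Chebotarev's theorem they hold on all of $\cG$.

So if $T$ is a maximal torus of $\cG^\circ$, every weight of $T$ on $W$ is rationally equal to $\nu+\frac d2c$ for some $\nu\in\Theta\Omega$. A Levi subgroup of $\cG^\circ$ is therefore isogenous to $\hat G\times\mathbb{G}_m$, and under it $W$ is a sum of minuscule representations $r_{\theta\mu}$. By the bound on minimal polynomials only one of these occurs. Call it $V$.

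The same bound, applied to $tu$ for generic $t\in T$, shows that no unipotent element $u\ne1$ centralises $T$. The Lie algebra of the unipotent radical of $\cG^\circ$ embeds in $\End W$, on which the centre of the Levi subgroup acts trivially. So it has a zero weight unless it vanishes. Hence $\cG^\circ$ is reductive.

We can now write $W=V\otimes V_0$, where each $g\in\cG$ acts as $g_V\otimes g_0$. The operator $g_0$ has finite order modulo scalars, and $g_V$ is determined up to a scalar by $\rho(g)$. The eigenvalues of $\sigma^k$ on $W$ are thus the products of the eigenvalues of $q^{kd/2}r_{\mu'}(s_q^k)$ with the eigenvalues $z$ of a suitable multiple of $g_0$. Here $\mu'\in\Theta\mu$ is fixed by $\sigma^k$. Since $W$ is of type $(x,\mu)$, each $z$ satisfies
\begin{equation}\label{eq:spec}
z\cdot\{\text{eigenvalues of }r_{\mu'}(s_q^k)\}\subset\{\text{eigenvalues of }r_{\mu}(s_q^k)\}.
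\end{equation}

We claim that outside a nowhere dense closed subset of each coset $\hat G_\mu\rtimes\gamma$, such an inclusion forces $\mu'=\mu$ and $z=1$. Up to conjugacy we need only consider elements $t\gamma$, with $t$ in the identity component $T_0$ of $\hat T^\gamma$. Their eigenvalues are roots of unity times the values at $t$ of weights. The highest weight occurs once, with root of unity $1$.

If the inclusion holds on a dense subset of $T_0$, it holds identically with $z=z_0\omega(t)$, for a constant $z_0$ and a character $\omega$. The restrictions to $T_0$ of the two sets of weights have the same cardinality, and both have barycentre $0$. So the two sets coincide and $\omega=0$. Comparing highest weights gives $\mu'=\mu$ and $z_0=1$, as claimed.

Every component of $\cG$ contains Frobenius elements to which the claim applies. So $g_0$ is always scalar, and $W$ is a multiple of an irreducible representation $R$ with the stated characteristic polynomials. Applying this to a direct sum shows that $R$ is independent of $W$.
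\end{proof}

\begin{prop}\label{prop:gen}
Let $x$ be a Steinberg eigensystem. Let $W$ be the $x$-eigenspace, or the largest quotient on which the Hecke algebra acts by $x$, of one of the cohomology groups of Proposition \ref{prop:ES}. The action of $\G_E$ on $W$ extends to a continuous action of $\G^\pl_\mu/\G^c$, with the following properties.

(i) Every $\G_E$-equivariant map between two such spaces is $\G^\pl_\mu$-equivariant.

(ii) If $\sigma\in\G_\tau$ is a Frobenius element at a good prime and $x(D_{\sigma,\tau})\ne0$, then $\varphi_{\sigma,\tau}$ acts on $W$ as $\sigma_{[\tau]}$.

(iii) Outside a set of primes of density zero, $x(D_{\sigma,\tau})\neq0$ for all $\sigma$ and $\tau$.
\end{prop}

\begin{proof}
We may assume $W\ne0$. Consider the $\G_\Q$-orbits in $\cD$ of the vertices $\mu_\tau$, and choose one such vertex in each orbit. Proposition \ref{prop:St}(ii) and Lemma \ref{lem:R} give an irreducible representation of its stabiliser, and hence a $\G_\Q$-equivariant vector bundle on the orbit. By transport of structure, the fibre $R_\tau$ at $\mu_\tau$ is of type $(x,\mu_\tau)$ for every $\tau\in\Sigma'$. The group $\G^\pl$ acts on the bundle, so $\G^\pl_\mu/\G^c$ acts on
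\[
R^\otimes=\bigotimes_{\tau\in\Sigma'}R_\tau .
\]

Let $\sigma\in\G_E$ be a Frobenius element. Its characteristic polynomial on $R^\otimes$ is determined by those of the $\sigma^f$ on the $R_\tau$, where $f$ is the length of the $\sigma$-orbit of $\tau$. The representation $r_\mu$ is built from the $r_{\mu_\tau}$ by the same tensor construction. The map taking $g$ to the $\tau$-component of $g^f$ is surjective between the relevant cosets. So by Lemma \ref{lem:R}, when $\rho(\sigma)$ lies in a certain dense open set, $\sigma$ has characteristic polynomial $P_{\mu,\sigma}$ on both $R^\otimes$ and $R$.

Hence $R^\otimes|_{\G_E}\simeq R$, and $W=R^\otimes\otimes\Hom_{\G_E}(R^\otimes,W)$. This defines the action and proves (i).

The operator $\sigma_{[\tau]}$ satisfies the conditions of Lemma \ref{lem:pin}, because each $R_{\tau'}$ is of type $(x,\mu_{\tau'})$. So does $\varphi_{\sigma,\tau}$, by Proposition \ref{prop:ES}(ii). This proves (ii).

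The vanishing of $D_{\sigma,\tau}$ depends only on the image of the Satake parameter in the adjoint group. By Proposition \ref{prop:St}(i), it confines $\rho(\sigma)$ to a nowhere dense closed subset which is stable under conjugation. Since $\rho$ has Zariski dense image, (iii) follows from the $\ell$-adic Chebotarev theorem \cite{Se}.
\end{proof}

\section{The plectic action}

\begin{thm}\label{thm:main}
Let $K$ be a level, and $V$ a continuous finite-dimensional representation of $K_\ell$ over $\cO[1/\ell]$, for example any algebraic representation of $G$.

(i) On each of $H^i_c(S_K,V)$ and $H^i(S_K,V)$ there is a unique continuous action of $\G^\flat/\G^c$ which extends the action of $\G_E$, and in which $\sigma_{[\tau]}$ acts as $\varphi_{\sigma,\tau}$ for every $\tau\in\Sigma'$ and every Frobenius element $\sigma\in\G_\tau$ at a good prime.

(ii) These actions commute with Hecke correspondences and with the natural map $H^i_c\to H^i$. They preserve the image of integral cohomology.

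(iii) If $\ell$ does not divide the order of the Weyl group, then (i) and (ii) hold for every finitely generated $\cO$-module $V$ with a continuous action of $K_\ell$.
\end{thm}

\begin{proof}
Uniqueness follows from Chebotarev's theorem. For existence, put $\bar\G=\G^\flat/\G^c$. For a set of primes $Z$ of density zero, let $\cP_Z\subset\mathcal N\times\bar\G$ be the closed subgroup generated by the diagonal image of $\G_E$ and the pairs $(\varphi_{\sigma,\tau},\sigma_{[\tau]})$ at primes outside $Z$. Each $\cP_Z$ maps onto $\bar\G$. By compactness, so does their filtered intersection $\cP$.

For a set $Q$ of auxiliary primes, we consider morphisms $g\colon C_c\to C'$ of two kinds.
\begin{itemize}
\item[(A)] $C'=C_c$ and $g=f-1$. Here $f$ has trivial image in $\bar\G$, and lies in the group generated by $\cP$ and a single pair $(\varphi_{\sigma,\tau},\sigma_{[\tau]})$ at a good prime $q\notin Q$.
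\item[(B)] $C'=C$ and $g=f\psi-\psi f$, with $f\in\cP$.
\end{itemize}
The same formulae define maps on the cohomology of $S_K$. Let $w$ be the order of the Weyl group of $G$, and put $m=2d+1$. We shall prove that
\begin{equation}\label{eq:goal}
w^mg=0\quad\text{on $H^*_c(S_K,V)$, for every finite $\cO[K_\ell]$-module $V$.}
\end{equation}

This suffices. Indeed, by passing to the limit, \eqref{eq:goal} holds for lattices, so $g=0$ whenever $w$ is invertible. Case (A) with $f\in\cP$ shows that $\cP$ acts on $H^*_c$ through $\bar\G$. Next choose $p\in\cP$ lifting $\sigma_{[\tau]}$. Case (A) with $f=(\varphi_{\sigma,\tau},\sigma_{[\tau]})p^{-1}$ shows that $\sigma_{[\tau]}$ acts as $\varphi_{\sigma,\tau}$. The action on $H^*$ follows by duality, and case (B) gives the compatibility with $H^*_c\to H^*$. The other assertions of (ii) hold for all natural automorphisms.

We first treat sufficiently ramified characters of $\Delta$.

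\begin{prop}\label{prop:chi}
If $\chi(\delta_j)\ne0$ for some $j$, then $g$ vanishes on $M_{c,\chi}$.
\end{prop}

\begin{proof}
In case (A) we may replace $g$ by $\psi g$, since $\psi$ is injective by (C1). In both cases we then have a $G(\Q_\ell)$-equivariant map $M_{c,\chi}\to M_\chi$. Suppose that it is nonzero. By (C3) its image has positive rank. Its rank over $\Lambda_U$ is therefore $c_0/\operatorname{vol}(U)$, for a constant $c_0>0$ independent of $U$.

Fix the level away from $v$, taking it to be $K_0(Q)$ away from $\ell$, and pass to the direct limit over the level at $v$. Let $Y_\lambda$ be the image of
\[
g\colon \varinjlim H^d_c(S,V_\lambda\otimes\chi)\to\varinjlim H^d(S,V_\lambda\otimes\chi).
\]
This is an admissible representation of $H(F_v)$, with a commuting action of the spherical Hecke algebra. It lies in $H^d_!+fH^d_!$, so all its constituents occur in interior cohomology.

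The trace of $f_{EP}$ on $Y_\lambda$ is the alternating sum of the ranks of $g$ at the levels $U_{\mathfrak f}$, with coefficients twisted by $\varepsilon_{\mathfrak f}$. By Lemma \ref{lem:av}, for a suitable normalisation of measures,
\[
\Av\bigl(\operatorname{tr}(f_{EP}\mid Y_\lambda)\bigr)=c_0f_{EP}(1)\ne0 .
\]

Nongeneric weights do not contribute to this average. In case (A), neither do the eigensystems with $x(D_{\sigma,\tau})=0$. Indeed, by Shin's theorem for groups with trivial centre \cite[\S5]{Sh}, the Satake parameters at $q$ in the cuspidal cohomology of fixed level become equidistributed for Plancherel measure as $\lambda$ moves away from the walls. The zero set of $D_{\sigma,\tau}$ is closed and has measure zero, so these eigensystems account for a subspace of dimension $o(\dim V_\lambda)$.

Hence for some generic $\lambda$, a Steinberg eigensystem $x$ occurs in $Y_\lambda$, and in case (A) we may assume that $x(D_{\sigma,\tau})\ne0$. Fix a level at $v$ at which it occurs. The Hecke algebra acts semisimply on $H^d_!$. So on the generalised $x$-eigenspace of $H^d_c$, the map $\psi$ factors through a map $W_c\to W$. Here $W_c$ is the largest quotient of $H^d_c$ on which the Hecke algebra acts by $x$, and $W$ is the $x$-eigenspace of $H^d$.

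By Proposition \ref{prop:gen}(ii) and (iii), some $\cP_Z$ acts on $W_c$ and $W$ through $\bar\G$. In case (A) so does the extra generator. Thus $f=1$ on $W_c$ in case (A). In case (B), $f$ commutes with $W_c\to W$ by Proposition \ref{prop:gen}(i). In either case $g$ vanishes on the generalised $x$-eigenspace, which is a contradiction.
\end{proof}

To return to the trivial character, we use a finite-level form of the acyclicity lemma of commutative algebra.

\begin{lem}\label{lem:depth}
Let $(A,\fm)$ be a Noetherian local ring, and $x_1,\dots,x_m\in\fm$ a regular sequence. Let $0\le e<m$ and $a\ge1$. There is an integer $b\ge a$ with the following property.

Let $I\subset\fm^b$ be an ideal, $\cE$ a bounded complex of flat $A/I$-modules in degrees $\ge-e$, and $g\in H^0(\cE)$. Suppose that every $x_j$ annihilates $g$, and annihilates $H^i(\cE)$ for all $i<0$. Then $g$ maps to zero in $H^0(\cE/\fm^a\cE)$.
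\end{lem}

\begin{proof}
Put $y_j=x_j^{e+1}$. Let $\cK=\bigotimes_j[A\xrightarrow{y_j}A]$ be the Koszul complex, placed in degrees $[0,m]$, with its projection to $A$.

Let $\mathcal T\subset\tau_{\le0}\cE$ be the subcomplex with the same terms in negative degrees and with $H^0(\mathcal T)=Ag$. It has at most $e+1$ nonzero cohomology groups, each killed by $x_j$. So $y_j$ acts on $\mathcal T$ as zero in the derived category. Treating one $j$ at a time, we see that $\cK\otimes\mathcal T\to\mathcal T$ has a section. Hence $g$ lifts to $H^0(\cK\otimes\cE)$.

The complex $\cK$ is exact in degrees $<m$. By the Artin--Rees lemma, the inverse systems $(H^i(\cK/\fm^n))_n$ are pro-zero for $i<m$. Choose $b$ so that
\[
\tau_{<m}(\cK/\fm^b)\to\tau_{<m}(\cK/\fm^a)
\]
is a composite of $m$ transition maps, each zero on cohomology. This composite is zero in $D(A/\fm^b)$. Therefore $\cK/\fm^b\to\cK/\fm^a$ factors in $D(A/\fm^b)$ through $P[-m]$, where $P=H^m(\cK/\fm^b)$.

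Now tensor with the flat complex $\cE/\fm^b\cE$. The complex $P[-m]\otimes\cE$ lies in degrees $\ge m-e>0$. So the lift of $g$ dies modulo $\fm^a$, and hence so does $g$.
\end{proof}

We can now prove \eqref{eq:goal}. Let $A$ be the completed group algebra of $(X_*(T)\otimes\Z_\ell)^m$ over $\cO$, which is a power series ring. For any $Q$ with $\#Q=m$, our chosen generators of the $\F_{q_j}^*$ give a surjection $A\to\cO[\Delta]$. The $\delta_j$ lift to elements of $A$ which are independent of $Q$. These lifts involve disjoint sets of variables and are nonzero modulo a uniformiser of $\cO$. So they form a regular sequence in the maximal ideal $\fm$.

Put $\cE=\Hom^\bullet_{\Lambda[\Delta]}(C_c,C')$. This is a complex of flat $\cO[\Delta]$-modules in degrees $[-2d,2d]$, and $g\in H^0(\cE)$. By (C1) there is a triangle
\[
M_c[-d]\to C_c\to\tau_{>d}C_c\to,
\]
and by (C2) the element $\delta_j^d$ acts as zero on its third term. Since $C'$ has no cohomology below degree $d$, it follows that $\delta_j^d$ annihilates $H^i(\cE)$ for $i<0$. It also annihilates the kernel of $H^0(\cE)\to\Hom(M_c,H^d(C'))$.

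By Proposition \ref{prop:chi}, $\delta_jg$ vanishes on $M_{c,\chi}$ for every character $\chi$. Since $H^d(C')$ is $\cO$-torsion-free, $\delta_jg$ lies in this kernel. So the hypotheses of Lemma \ref{lem:depth} hold with $x_j=\delta_j^{d+1}$ and $e=2d$, whatever the choice of $Q$.

Let $V$ be killed by $\ell^n$. Choose $a$ such that the augmentation $A\to\cO/\ell^n$ kills $\fm^a$, and let $b$ be given by the lemma. Choose $Q$, avoiding $q$ in case (A), with all $q_j$ so close to $1$ in $\Z_\ell$ that $q_j\equiv1\pmod{\ell^n}$ and the kernel of $A\to\cO[\Delta]$ lies in $\fm^b$.

By the lemma, $g$ becomes $\Lambda$-linearly null-homotopic after base change along $\cO[\Delta]\to\cO/\ell^n$. So $g$ vanishes on $H^*_c(S_{K_0(Q)},V)$. Pullback followed by trace shows that $[K:K_0(Q)]\,g$ vanishes on $H^*_c(S_K,V)$. By the Bruhat decomposition, $[K:K_0(Q)]\equiv w^m\pmod{\ell^n}$. This proves \eqref{eq:goal}, and the theorem.
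\end{proof}

\section{Further remarks}

The conjecture of \cite{NS} is stated for complexes. It asks that the intersection cohomology complex of the minimal compactification $S^*_K$ should lift canonically from $D^b(\G_E,\Qlbar)$ to $D^b(\G^\pl_\mu,\Qlbar)$.

\begin{cor}\label{cor:plectic}
Suppose that $S_K$ is compact or that $\lambda$ is regular. Then the intersection cohomology complex of $S_K^*$ with coefficients in $V_\lambda$ has a canonical lift to $D^b(\G^\flat,\Qlbar)$. The lift is compatible with Hecke correspondences, and on cohomology the elements $\sigma_{[\tau]}$ act as the partial Frobenius operators at all good primes. If \eqref{eq:generic} holds, this is a lift to the whole plectic reflex group, so that \cite[Conjecture 6.1]{NS} holds for $S_K$ and $V_\lambda$.
\end{cor}

\begin{proof}
If $\lambda$ is regular, the intersection cohomology is the $L^2$-cohomology by the theorem of Looijenga and Saper--Stern. It is therefore concentrated in degree $d$ and equal to $H^d_!$. Theorem \ref{thm:main}(ii) gives the action on this group.

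If $S_K$ is compact, the canonical class is ample and invariant under Hecke correspondences. The hard Lefschetz theorem and the first of the canonical splittings of \cite{De2} give a Hecke-equivariant isomorphism
\[
R\G(S_K,V_\lambda)\simeq\bigoplus_iH^i(S_K,V_\lambda)[-i]
\]
in $D^b(\G_E,\Qlbar)$. Theorem \ref{thm:main} lifts the right-hand side.
\end{proof}

For example, \eqref{eq:generic} holds for all forms of $PGSp_{2g}$ and $SO_{2n+1}$ over a real quadratic field or a noncyclic totally real cubic field. Whenever \eqref{eq:generic} holds, Theorem \ref{thm:main} gives an action of $\G^\pl_\mu$ on the entire cohomology of a noncompact $S_K$, Eisenstein classes included. This is the analogue of the plectic action obtained in \cite{DS} for Hilbert modular varieties.

The constant in \eqref{eq:goal} does not depend on $K_\ell$ or $V$. So $\G^\flat$ also acts on completed cohomology in all degrees, commuting with $G(\Q_\ell)$, after inverting the order of the Weyl group.

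We have not proved the following.
\begin{itemize}
\item When $\G^\flat\ne\G^\pl_\mu$, we do not construct the action of the finitely many remaining cosets. They act on Steinberg eigenspaces by Proposition \ref{prop:gen}, but we do not know that they act by natural automorphisms.
\item For noncompact $S_K$ and singular $\lambda$, the theorem covers $H^*$, $H^*_c$ and $H^*_!$, but not all of the intersection cohomology.
\item The lift in Corollary \ref{cor:plectic} is the direct sum of its cohomology groups. We make no claim about compatibility with cup products or with morphisms of Shimura data.
\item We have not treated groups with nontrivial centre, or Shimura data which are not of abelian type.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}. arXiv:2607.11763.
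\bibitem{AB} K.~Ardakov, K.~Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}. Trans. Amer. Math. Soc. 359 (2007).
\bibitem{AW} K.~Ardakov, S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}. Ann. of Math. 178 (2013).
\bibitem{Ar} J.~Arthur, \emph{The endoscopic classification of representations}. AMS Colloquium Publications 61 (2013).
\bibitem{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}. Preprint.
\bibitem{BC} J.~Bella\"iche, G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}. Compos. Math. 147 (2011).
\bibitem{BM} B.~Bhatt, A.~Mathew, \emph{The arc-topology}. Duke Math. J. 170 (2021).
\bibitem{BP} G.~Boxer, V.~Pilloni, \emph{Higher Coleman theory}. arXiv:2110.10251.
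\bibitem{Ca} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}. Algebra Number Theory 8 (2014).
\bibitem{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}. Ann. of Math. 186 (2017).
\bibitem{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}. arXiv:2603.24921.
\bibitem{DS} C.~Davidescu, A.~J.~Scholl, \emph{Extensions in the cohomology of Hilbert modular varieties}. arXiv preprint (2020).
\bibitem{De1} P.~Deligne, \emph{Vari\'et\'es de Shimura}. Proc. Sympos. Pure Math. 33, part 2 (1979).
\bibitem{De2} P.~Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}. Proc. Sympos. Pure Math. 55, part 1 (1994).
\bibitem{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}. arXiv:2102.13459.
\bibitem{Fu} W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}. arXiv:2201.11190.
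\bibitem{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}. arXiv:2611.26750.
\bibitem{Ham} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shahidi's constant term formula}. Preprint (2022).
\bibitem{HJ} D.~Hansen, C.~Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}. arXiv:2011.03951.
\bibitem{JP} Y.~Jiang, L.~Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}. arXiv:2609.34465.
\bibitem{Ko} R.~Kottwitz, \emph{Tamagawa numbers}. Ann. of Math. 127 (1988).
\bibitem{KS} A.~Kret, S.~W.~Shin, \emph{Galois representations for general symplectic groups}. arXiv:1609.04223.
\bibitem{La} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base}. Ast\'erisque 257 (1999).
\bibitem{Lee} S.~Y.~Lee, \emph{Semisimplicity of \'etale cohomology of certain Shimura varieties}. arXiv:2206.07283.
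\bibitem{LH1} S.~D.~Li-Huerta, \emph{The plectic conjecture over function fields}. arXiv:2106.05382.
\bibitem{LH2} S.~D.~Li-Huerta, \emph{The plectic conjecture over local fields}. Preprint.
\bibitem{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}. Mem. Amer. Math. Soc. 235 (2015).
\bibitem{Ne} J.~Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}. Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{NS} J.~Nekov\'a\v{r}, A.~J.~Scholl, \emph{Introduction to plectic cohomology}. Contemp. Math. 664 (2016).
\bibitem{Se} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}. Publ. Math. IH\'ES 54 (1981).
\bibitem{Sh} S.~W.~Shin, \emph{Automorphic Plancherel density theorem}. Israel J. Math. 192 (2012).
\bibitem{Vi} M.-F.~Vign\'eras, \emph{The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I}. Compos. Math. 152 (2016).
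\end{thebibliography}

\end{document}
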